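\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Vbf}{\mathbf V}
\newcommand{\ktilde}{\widetilde k}

\begin{document}

\title[Isolated branch points]{Isolated branch points of minimal hypersurfaces\\
by doubling a hyperplane along a ray}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\ge4$ we construct a proper minimal immersion of the punctured
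$m$-ball into the punctured unit ball of Euclidean $\R^{m+1}$, whose tangent
cone at the puncture is a hyperplane of multiplicity two. The hypersurface
consists of two sheets joined by a catenoidal bridge which runs along a ray
into the puncture. At scale $r$ its relative distance from the tangent plane
is of order $|\log r|^{-1/(m-3)}$. Hence a stationary integral varifold need
not approach a planar tangent cone at any power rate, and need not be a
multivalued graph near a branch point. Moreover the branch set of a minimal
hypersurface of dimension at least four can be a single point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The problem and its background}

Let $\Vbf$ be a stationary integral $m$-varifold in an open subset of Euclidean
space. If a tangent cone of $\Vbf$ at a point is a plane of multiplicity one,
then $\Vbf$ is smooth nearby by Allard's theorem \cite{All}. If the plane has
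higher multiplicity, and $\Vbf$ is not locally a sum of smooth embedded
submanifolds, we call the point a \emph{branch point}. Branch points are the
main difficulty in the regularity theory of stationary varifolds; see for
example \cite{BDF}.

The Euclidean examples we know of include classical branch points of surfaces,
branch points of complex varieties, and the examples of Krummel \cite{Kr}.
They suggest the following questions.
\begin{enumerate}
\item[(Q1)] Do the rescalings of $\Vbf$ at a branch point approach the tangent
plane at a rate $O(r^\alpha)$ for some $\alpha>0$?
\item[(Q2)] Is $\Vbf$ near a branch point a multivalued graph over the tangent
plane, or can its sheets be joined by catenoidal necks at arbitrarily small
scales?
\item[(Q3)] For $m\ge3$, is an isolated singularity of an immersed minimal
hypersurface removable if it has a planar tangent cone?
\end{enumerate}

The known positive results need a further hypothesis. Simon and Wickramasekera
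\cite{SW} proved that a stationary two-valued $C^{1,\alpha}$ graph is
$C^{1,1/2}$, and that its branch set is empty or has dimension exactly $m-2$.
For two-sided stable hypersurfaces which are immersed outside a set of
vanishing $(m-2)$-dimensional measure, Bellettini \cite{Be} ruled out branch
points, and Minter and Xiao \cite{MX} obtained the optimal bound on the
singular set. Becker-Kahn, Minter and Wickramasekera \cite{BMW} proved a
regularity theorem with power decay near planes of multiplicity two, under a
topological condition on the region where the density is less than two. A
small catenoid shows that such a theorem needs some condition. The catenoid
however has a neck at only one scale and has no branch point, so it does not
decide (Q1)--(Q3). As far as we know these questions have been open in
Euclidean space.

In this article we answer all three, in every dimension $m\ge4$, already in
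codimension one and multiplicity two (see Theorem \ref{Tmain}). We construct
an immersed minimal hypersurface with an isolated branch point, which has a
neck at every scale and approaches its tangent plane at the rate
$|\log r|^{-1/(m-3)}$.

The closest earlier work is that of Adams and Simon \cite{AS}, who constructed
minimal submanifolds converging logarithmically to cones. Their cones have
multiplicity one and a smooth link with a nonintegrable Jacobi field. When all
Jacobi fields of the link are integrable, convergence with multiplicity one
takes place at a power rate by Allard and Almgren \cite{AA}. All Jacobi fields
of the equator are integrable, and the slow convergence here is caused by the
neck.

The result has the following limits. Our hypersurfaces are immersed and not
embedded. We do not treat $m=3$, and we say nothing about the problem of
Gulliver and Lawson \cite{GL} on isolated singularities of embedded minimal
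surfaces in $\R^3$. The tangent cone in our examples is unique, so we also do
not decide whether tangent cones are always unique.

\subsection*{Outline of the construction}

Put $n=m-1$ and $s=-\log r$. The intersection of our hypersurface with a
sphere about the origin resembles two great $n$-spheres, tilted away from the
equator by opposite small angles. They are joined by a catenoidal bridge of
waist $\eps$ at one of the two places where they are farthest apart. The
height of the bridge must match the separation of the spheres, so the angle is
proportional to $\eps$. The bridge exerts on each sphere a torque of order
$\eps^{n-1}$, and this link therefore cannot be perturbed to a minimal one.

We balance the torque by letting $\eps$ depend on $s$. This leads to an
equation $\eps'\approx-\kappa\eps^{n-1}$ with $\kappa>0$, so the bridge closes
as $s\to\infty$, but only like a power of $s$. We first solve the minimal
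surface equation to infinite order in $\eps$. To remove the remaining error we
need a right inverse of the linearized operator. The instability of the
catenoid produces modes which oscillate in $s$ with frequency of order
$1/\eps$, and we control them by an energy estimate which uses the first order
term of the operator.

Several ingredients come from earlier work. The reduction to an ordinary
differential equation for a slow mode follows Simon \cite{Si} and Adams and
Simon \cite{AS}. The bridges are pieces of Otsuki's rotational hypersurfaces
\cite{Ot}. Joining two copies of the equator by exactly minimal rotational
bridges, and expressing the obstruction by the balancing formula, are
techniques of Kapouleas' doubling construction \cite{Ka}. Approximate
solutions of high order were used to offset a polynomial loss in the linear
theory by Malchiodi and Montenegro \cite{MM}.

\subsection*{Plan of the article}

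In section 2 we write the minimal surface equation on a cylinder and define
the links. In section 3 we solve the linearized equation on the links and
construct the initial hypersurface. In section 4 we solve the linearized
equation on the initial hypersurface and estimate the nonlinear terms. In
section 5 we state and prove the main results.

\subsection*{Notation and conventions}

Throughout $n\ge3$ and $m=n+1$. We write points of $\R^{n+2}$ as
$(x,y,z)\in\R\times\R^n\times\R$, and we put $\rho:=|y|$ and $P:=\{z=0\}$. The
group $\Gcal$ is generated by $O(n)$ acting on $y$ and by the reflection
through $P$. Hypersurfaces, their unit normals, and functions on them are
$\Gcal$-invariant unless we say otherwise. Mean curvature is the divergence of
the unit normal. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on
$(-\infty,1/4]$ and $\chi=0$ on $[1/2,\infty)$. Constants $C$ do not depend on
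$\eps$ or $s$. Finally
\[
T:=\int_1^\infty\frac{d\tau}{\sqrt{\tau^{2n-2}-1}},
\qquad
\kappa:=\frac{|\Sph^{n-1}|}{T\,|\Sph^n|}.
\]
The integral converges because $n\ge3$.

\section{The cylinder and the links}

\subsection*{The equation on the cylinder}

The map $\Pi:\R\times\Sph^{n+1}\to\R^{n+2}$ given by $\Pi(s,q)=e^{-s}q$ pulls
the Euclidean metric back to $e^{-2s}$ times the product metric. Let $\Sigma$
be a hypersurface in the product, with unit normal $N$ and mean curvature $H$.
Then $\Pi(\Sigma)$ is minimal if and only if
\begin{equation}
\Hcal:=H-m\langle\partial_s,N\rangle
\end{equation}
vanishes. Under a normal variation $wN$ the first variation of $\Hcal$ is
$-\Lcal w$, where
\begin{equation}
\label{EL}
\Lcal w:=\Delta_\Sigma w-m\langle\nabla_\Sigma s,\nabla_\Sigma w\rangle+Qw,
\qquad Q:=|A_\Sigma|^2+\operatorname{Ric}(N,N).
\end{equation}
The formal adjoint of $\Lcal$ is
$\Lcal^*w=\Delta_\Sigma w+m\operatorname{div}_\Sigma(w\nabla_\Sigma s)+Qw$.

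Suppose that $\Sigma$ is swept out by hypersurfaces $\Lambda(s)$ of
$\Sph^{n+1}$. We denote their unit normal, second fundamental form, mean
curvature, metric, volume element and gradient by $\nu$, $A$, $h$, $g_s$,
$d\mu$ and $\nabla$. We parametrize them so that their velocity is normal,
equal to $v\nu$, and a prime denotes $\partial_s$ in this parametrization.
With $W:=\sqrt{1+v^2}$, the metric of $\Sigma$ is $W^2ds^2+g_s$ and
$N=(\nu-v\partial_s)/W$. Since $\nu'=-\nabla v$, the blocks of $A_\Sigma$ in
an adapted orthonormal frame are $A/W$, $-\nabla v/W^2$ and $-v'/W^3$.
Therefore
\begin{equation}
\label{Esweep}
\begin{gathered}
W\Hcal=h+mv-\frac{v'}{W^2},
\qquad
Q=\frac{n+|A|^2}{W^2}+\frac{2|\nabla v|^2}{W^4}+\frac{(v')^2}{W^6},
\\
g_s'=2vA,\qquad (d\mu)'=vh\,d\mu .
\end{gathered}
\end{equation}

\subsection*{The links $\Lambda_\eps$}

Let $R_\theta$ be the rotation by $\theta$ in the $xz$-plane, and let $K$ be
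the Killing field which generates it. On $\Sph^{n+1}$ we write
$x+iz=\sqrt{1-\rho^2}\,e^{i\theta}$. An $O(n)$-invariant hypersurface of
$\Sph^{n+1}$ is minimal when its profile curve is a geodesic of
\[
\rho^{2n-2}\Big(\frac{d\rho^2}{1-\rho^2}+(1-\rho^2)\,d\theta^2\Big).
\]
Consider the geodesic on which $\rho$ has a small minimum $\eps$ at
$\theta=0$. With a dot denoting the derivative in spherical arclength,
Clairaut's relation gives
\begin{equation}
\label{EClairaut}
\rho^{n-1}(1-\rho^2)\,\dot\theta=c,
\qquad
\dot\rho^2=1-\rho^2-c^2\rho^{2-2n},
\qquad
c:=\eps^{n-1}\sqrt{1-\eps^2}.
\end{equation}

Let $E:=\Sph^{n+1}\cap P$ be the equator and $p_0:=(1,0,0)$. We fix a smooth
positive $O(n)$-invariant function $\varrho$ on $E\setminus\{p_0\}$ which
equals $\rho$ on $\{x>0,\ \rho\le1/4\}$.

\begin{definition}
\label{Dlink}
For small $\eps>0$ we define $\theta_\eps$ on $E\setminus\{x>0,\ \rho<\eps\}$
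as follows. On $\{x>0,\ \eps\le\rho\le1/2\}$,
\[
\theta_\eps:=\int_\eps^\rho
\frac{\chi(\sigma)\,c\,d\sigma}
{(1-\sigma^2)\sqrt{\sigma^{2n-2}(1-\sigma^2)-c^2}}.
\]
Elsewhere $\theta_\eps$ equals the value $\bar\theta(\eps)$ of this integral
at $\rho=1/2$. We let $\Lambda^+_\eps$ be the image of
$p\mapsto R_{\theta_\eps(p)}p$, and $\Lambda_\eps$ the union of
$\Lambda_\eps^+$ and its reflection through $P$. We transfer $\varrho$ to
$\Lambda_\eps$ by this parametrization.
\end{definition}

We call $\partial\Lambda_\eps^+$ the \emph{waist}, $\{x>0,\ \rho\le1/4\}$ the
\emph{bridge}, and $\{x>0,\ 1/4\le\rho\le1/2\}$ the \emph{transition region}.
By \eqref{EClairaut} the bridge is smooth and minimal, also across the waist.
Beyond the transition region $\Lambda_\eps^+$ lies in the great sphere
$R_{\bar\theta}E$. Thus $\Lambda_\eps$ is a smoothly immersed $n$-sphere.

We choose $\nu$ so that $k:=\langle K,\nu\rangle$ equals $\dot\rho\ge0$ on the
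bridge in $\Lambda_\eps^+$. The function $k$ is odd under the reflection, and
we use it only on $\Lambda_\eps^+$. We denote by $\zeta$ the normal velocity
of $\Lambda_\eps$ with respect to $\eps$.

If we magnify $\Lambda_\eps\cap\{\varrho\le3\eps\}$ about $p_0$ by the factor
$1/\eps$, we obtain a family which extends smoothly to $\eps=0$, because
solutions of the geodesic equation depend smoothly on parameters. The limit is
a piece of the $n$-dimensional catenoid of waist one.

\begin{definition}
\label{DS}
A smooth family $f$ of functions or tensor fields on $\Lambda_\eps$, or on
$\Lambda_\eps^+$, belongs to $\Scal$ if the following are bounded uniformly in
small $\eps$, for all $i,j\ge0$.
\newline
(i). On $\{\varrho\le3\eps\}$, the derivatives
$(\eps\partial_\eps)^i\nabla^jf$, taken in a smooth parametrization of the
magnified family.
\newline
(ii). On $\{\varrho\ge2\eps\}$, the derivatives
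$(\eps\partial_\eps)^i\varrho^j\nabla^jf$, taken in the parametrization by $E$.
\end{definition}

Functions of $\eps$ alone are included. The class $\Scal$ is an algebra which
contains $\eps/\varrho$ and is preserved by $\varrho\nabla$.

\begin{lemma}
\label{Llink}
The following hold.
\newline
(i). $A\in\eps^{n-1}\varrho^{-n}\Scal$. Moreover $h\in\eps^{n-1}\Scal$, and
$h$ is supported in the transition region.
\newline
(ii). $k,\zeta\in\Scal$. As $\eps\to0$ we have $\theta_\eps/\eps\to T$,
$k\to x$ and $\zeta\to Tx$, smoothly on compact subsets of
$E\setminus\{p_0\}$.
\newline
(iii). $\int_{\Lambda_\eps^+}hk\,d\mu=|\Sph^{n-1}|\,c$.
\end{lemma}

\begin{proof}
The substitution $\sigma=\eps\tau$ gives
\[
\frac{\theta_\eps}{\eps}=\int_1^{\rho/\eps}
\frac{\chi(\eps\tau)\sqrt{1-\eps^2}\;d\tau}
{(1-\eps^2\tau^2)\sqrt{(\tau^{2n-2}-1)-\eps^2(\tau^{2n}-1)}}.
\]
We have $\tau^{2n}-1\le\frac32\tau^2(\tau^{2n-2}-1)$ and $\eps\tau\le1/2$. So
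the integrand and its $\eps\partial_\eps$ derivatives are bounded by
multiples of the integrable function $(\tau^{2n-2}-1)^{-1/2}$. It follows that
$\bar\theta\in\eps\Scal$, that $\bar\theta/\eps$ and $d\bar\theta/d\eps$ tend
to $T$, and that
\[
\theta_\eps-\bar\theta\in\eps^{n-1}\varrho^{2-n}\Scal
\qquad\text{on }\{\varrho\ge2\eps\}.
\]
On this region $\Lambda_\eps^+$ is thus a perturbation of this size of the
totally geodesic $R_{\bar\theta}E$, and $\zeta=k\,\partial_\eps\theta_\eps$.
This proves (i) and (ii) there. On $\{\varrho\le3\eps\}$ they follow from the
smoothness of the magnified family.

Since $K$ is Killing, $\operatorname{div}K^\top+hk=0$. Along the waist the
outward conormal of $\Lambda_\eps^+$ is $-K/|K|$, and $|K|=\sqrt{1-\eps^2}$.
The divergence theorem gives (iii).
\end{proof}

From now on $\partial_\eps$ denotes the derivative along the normal
trajectories of the family. This changes $\eps\partial_\eps$ in \ref{DS} by a
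tangential vector field in $\varrho\Scal$, so $\eps\partial_\eps$ still
preserves $\Scal$. The normal trajectories preserve the waist by symmetry.
Hence the integral over $\Lambda_\eps^+$ of an element of $\Scal$ is in
$\Scal$.

\section{Balancing and the initial hypersurface}

\subsection*{The linearized equation on the links}

Let $L:=\Delta+|A|^2+n$ on $\Lambda_\eps$. On $O(n)$-invariant functions $L$
is an ordinary differential operator along the profile curve. The profile of
$\Lambda^+_\eps$ runs from the waist to the point $-R_{\bar\theta}p_0$, which
we call the \emph{pole}.

\begin{lemma}
\label{Lktilde}
There is a smooth $O(n)$-invariant function $\ktilde$ on $\Lambda_\eps^+$ with
$L\ktilde=0$ and $\ktilde-k\in\eps\Scal$.
\end{lemma}

\begin{proof}
We take $\ktilde=k$ beyond the transition region, and continue it to the waist
as a solution of $L\ktilde=0$. Since
$Lk=\langle K,\nabla h\rangle\in\eps^{n-1}\Scal$, we have
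$\ktilde-k\in\eps^{n-1}\Scal$ on the transition region.

On the bridge both $k$ and $\zeta$ are Jacobi fields. At the waist
\eqref{EClairaut} gives
\[
k=0,\qquad \dot k=\ddot\rho=\frac{n-1-n\eps^2}{\eps},
\qquad\zeta=-\frac1{\sqrt{1-\eps^2}}.
\]
Their Wronskian is constant and therefore equals
\[
\rho^{n-1}(\zeta\dot k-k\dot\zeta)
=-\eps^{n-2}\,\frac{n-1-n\eps^2}{\sqrt{1-\eps^2}}.
\]
By matching Cauchy data at $\rho=1/4$ we see that on the bridge $\ktilde-k$ is
a combination of $k$ and $\zeta$ with coefficients in $\eps\Scal$.
\end{proof}

By \ref{Llink}(ii) and dominated convergence,
\begin{equation}
\label{Edenom}
m\int_{\Lambda_\eps^+}\zeta\ktilde\,d\mu
\longrightarrow mT\int_Ex^2=T\,|\Sph^n|
\qquad\text{as }\eps\to0.
\end{equation}

\begin{lemma}
\label{Lsolve}
Given a function $f\in\Scal$ on $\Lambda_\eps$, let
\[
a:=\frac{\int_{\Lambda_\eps^+}f\ktilde\,d\mu}
{m\int_{\Lambda_\eps^+}\zeta\ktilde\,d\mu}.
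\]
Then $a\in\Scal$, and there is $u\in\varrho^2\Scal$ with $Lu+ma\zeta=f$ on
$\Lambda_\eps$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{Edenom}. Replacing $f$ by $f-ma\zeta$, we
may assume that $\int_{\Lambda_\eps^+}f\ktilde\,d\mu=0$. Let $u$ solve $Lu=f$
with vanishing Cauchy data at the waist. By uniqueness $u$ is invariant under
the reflection. After magnification the equation on $\{\varrho\le3\eps\}$ has
uniformly smooth coefficients, so $u\in\eps^2\Scal$ there.

On the part of the bridge with $\rho\ge2\eps$, the function $k=\dot\rho$ is
bounded below, and the equation can be written as
\[
\partial_\rho\big(\rho^{n-1}k^3\,\partial_\rho(u/k)\big)=\rho^{n-1}f.
\]
Integration from $2\eps$ to $\rho$ maps $\varrho^j\Scal$ to
$\varrho^{j+1}\Scal$ for $j\ge0$. Two integrations give $u\in\varrho^2\Scal$
on the bridge.

On the rest of $\Lambda_\eps^+$ the coefficients are uniformly smooth, except
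at the pole. Near the pole $L$ is the operator $\Delta+n$ of the round sphere.
So $u$ is there the sum of a smooth solution, which lies in $\Scal$, and a
multiple of the singular radial solution of the homogeneous equation. We apply
Green's identity to $u$ and $\ktilde$ on $\Lambda_\eps^+$. The waist
contributes nothing and $\ktilde\ne0$ at the pole. Since
$\int f\ktilde\,d\mu=0$, the multiple vanishes.
\end{proof}

\subsection*{A solution to infinite order}

For $u\in\eps^{n-1}\varrho^2\Scal$ let $\Lambda_\eps^u$ be the normal graph of
$u$ over $\Lambda_\eps$ in $\Sph^{n+1}$. Let $h_u$ be its mean curvature,
$\zeta_u$ its normal velocity with respect to $\eps$, and $\partial_\eps^u$
the derivative along its normal trajectories. Suppose that $V=V(\eps)$, that
$\eps(s)$ solves $\eps'=-V(\eps)$, and that $\Lambda(s)=\Lambda^u_{\eps(s)}$.
By \eqref{Esweep}, $W\Hcal$ then equals
\begin{equation}
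\Ecal(u,V):=h_u+mv+\frac{V\,\partial^u_\eps v}{1+v^2},
\qquad\text{where }v=-V\zeta_u.
\end{equation}

\begin{prop}
\label{Pformal}
There are $u\in\eps^{n-1}\varrho^2\Scal$ and $V=V(\eps)\in\eps^{n-1}\Scal$
such that $\Ecal(u,V)\in\eps^j\Scal$ for every $j$, and
$V/\eps^{n-1}\to\kappa$ as $\eps\to0$.
\end{prop}

\begin{proof}
Let $j\ge n-1$ and suppose that
\[
u\in\eps^{n-1}\varrho^2\Scal,\qquad V\in\eps^{n-1}\Scal,\qquad
\hat u\in\eps^j\varrho^2\Scal,\qquad\hat V\in\eps^j\Scal.
\]
We claim that
\begin{equation}
\label{Estep}
\Ecal(u+\hat u,V+\hat V)-\Ecal(u,V)+L\hat u+m\hat V\zeta\in\eps^{j+1}\Scal.
\end{equation}
After magnification by $1/\varrho$ about any point, the links have uniformly
bounded geometry. Taylor's formula therefore gives
\[
h_{u+\hat u}-h_u+L\hat u\in
\varrho^{-1}(\eps^{n-1}\varrho)(\eps^j\varrho)\,\Scal .
\]
The normal velocity contains one $\eps$-derivative of the graph function, so
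$\zeta_u-\zeta\in\eps^{n-2}\Scal$ and
$\zeta_{u+\hat u}-\zeta_u\in\eps^{j-1}\Scal$. Hence $v$ changes by
$-\hat V\zeta$ modulo $\eps^{j+n-2}\Scal$. Finally
$V\partial^u_\eps=(V/\eps)\,\eps\partial_\eps^u$ with
$V/\eps\in\eps^{n-2}\Scal$, and $\eps\partial_\eps^u$ changes by a tangential
field in $\eps^j\varrho\Scal$. So the last term of $\Ecal$ changes by an
element of $\eps^{j+n-2}\Scal$. Since $n\ge3$, this proves \eqref{Estep}.

We start from $\Ecal(0,0)=h\in\eps^{n-1}\Scal$. Whenever
$\Ecal(u,V)\in\eps^j\Scal$, Lemma \ref{Lsolve} provides
$\hat u_j\in\eps^j\varrho^2\Scal$ and $\hat V_j\in\eps^j\Scal$ with
$L\hat u_j+m\hat V_j\zeta=\Ecal(u,V)$. By \eqref{Estep}, adding them to
$(u,V)$ puts the error in $\eps^{j+1}\Scal$. As in Borel's lemma we define
\[
(u,V):=\sum_{j\ge n-1}\chi(\eps/\eps_j)\,(\hat u_j,\hat V_j),
\]
where $\eps_j\to0$ so fast that the tail starting with the $j$th term lies in
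$\eps^j\varrho^2\Scal\times\eps^j\Scal$ for every $j$. By \eqref{Estep} again,
$\Ecal(u,V)\in\eps^j\Scal$ for every $j$. The leading term of $V$ is
\[
\hat V_{n-1}=
\frac{\int_{\Lambda_\eps^+}h\ktilde\,d\mu}
{m\int_{\Lambda_\eps^+}\zeta\ktilde\,d\mu}
=(\kappa+o(1))\,\eps^{n-1},
\]
by \ref{Llink}(iii), \ref{Lktilde} and \eqref{Edenom}.
\end{proof}

\subsection*{The initial hypersurface}

Since $\kappa>0$, a solution of $\eps'=-V(\eps)$ with small positive initial
value exists for all later $s$ and tends to zero. Moreover
$(\eps^{2-n})'\to(n-2)\kappa$, so
\begin{equation}
\label{Eeps}
\eps(s)=(1+o(1))\,\big((n-2)\kappa s\big)^{-1/(n-2)}
\qquad\text{as }s\to\infty.
\end{equation}

\begin{definition}
We fix $u$ and $V$ as in \ref{Pformal}, and such a solution $\eps(s)$. The
initial hypersurface $\Sigma_0$ is swept out by
$\Lambda(s):=\Lambda^u_{\eps(s)}$ for large $s$.
\end{definition}

From now on the notation of \eqref{EL} and \eqref{Esweep} refers to
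$\Sigma_0$. We also put
\[
\vartheta:=(\eps/\varrho)^n,\qquad\psi:=\zeta_u/W .
\]

\begin{lemma}
\label{Linit}
The following hold on $\Sigma_0$.
\newline
(i). $\Hcal$ and all its derivatives are $O(s^{-j})$ for every $j$.
\newline
(ii). $|Q|\le C+C\eps^{2n-2}\varrho^{-2n}$.
\newline
(iii). $b:=(W^{-1}d\mu)'/(W^{-1}d\mu)$ satisfies $|b|\le Cs^{-2}$.
\newline
(iv). $|(Wg_s^{-1}d\mu)'|\le Cs^{-1}\vartheta\,d\mu$ and
$|(WQ\,d\mu)'|\le Cs^{-1}\vartheta\varrho^{-2}d\mu$.
\newline
(v). $|\psi|+\varrho|\nabla\psi|\le C$ and $|\psi'|+|\Lcal^*\psi|\le C/s$. As
$s\to\infty$, $\psi\to Tx$ on compact subsets of $E\setminus\{p_0\}$.
\newline
(vi). $\int_{\Lambda(s)}\vartheta\varrho^{-2}d\mu\le C/s$.
\end{lemma}

\begin{proof}
(i) follows from \ref{Pformal} and \eqref{Eeps}. We have
$v,h\in\eps^{n-1}\Scal$ and $A\in\eps^{n-1}\varrho^{-n}\Scal$. By
\eqref{Esweep} therefore
\[
W-1\in\eps^{2n-2}\Scal,\quad
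\frac{(d\mu)'}{d\mu}\in\eps^{2n-2}\Scal,\quad
g_s'\in\eps^{n-2}\vartheta\Scal,\quad
Q-n\in\eps^{2n-2}\varrho^{-2n}\Scal.
\]
Each $s$-derivative gains a factor $\eps^{n-2}$, which is comparable to $1/s$.
This gives (ii)--(iv), and all of (v) except the bound on $\Lcal^*\psi$.

Translations in $s$ preserve $\Hcal$, and $\langle\partial_s,N\rangle=V\psi$.
Hence $\Lcal(V\psi)=\langle\nabla_\Sigma s,\nabla_\Sigma\Hcal\rangle$, which
decays faster than every power of $s$. As a function of $s$, $V$ satisfies
$V'/V=O(s^{-1})$ and $V''/V=O(s^{-2})$, and we have
$\Delta_\Sigma s=b/W^2$. So $\Lcal\psi=O(1/s)$. Since
$(\Lcal^*-\Lcal)\psi=mW^{-2}(2\psi'+b\psi)$, (v) follows.

The integral in (vi) is at most
$C\eps^n\int_\eps^1t^{-3}dt\le C\eps^{n-2}$.
\end{proof}

\section{Linear and nonlinear estimates on the initial hypersurface}

We do not need to impose boundary conditions at the outer end of $\Sigma_0$.
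It is therefore enough to prove an a priori estimate for $\Lcal^*$ on
compactly supported functions. Recall that all functions are
$\Gcal$-invariant, and that $\nabla$ is the gradient along the links.

\subsection*{Estimates on slabs}

On the bridge $\varrho$ is comparable to $\eps+\ell$, where $\ell$ is the
distance from the waist, and the volume element is comparable to
$(\eps+\ell)^{n-1}d\ell$. Since $n\ge3$, the one-dimensional Hardy inequality
gives
\begin{equation}
\label{EHardy}
\int_{\Lambda(s)}\varrho^{-2}w^2\,d\mu
\le C\int_{\Lambda(s)}(|\nabla w|^2+w^2)\,d\mu .
\end{equation}

\begin{lemma}
\label{Lcore}
Given $R,\delta>0$ there is $C(R,\delta)$ such that the following holds for
all large $\sigma$. With $\eps=\eps(\sigma)$, and with integrals over
$\Sigma_0\cap\{\sigma<s<\sigma+\eps\}$,
\[
\eps^{-2}\int_{\{\varrho\le R\eps\}}w^2
\le\delta\int(|\nabla w|^2+w^2)
+C(R,\delta)\int\big((w')^2+(\Lcal^*w)^2\big).
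\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $w_j$ with $\sigma_j\to\infty$ and with
$j$ in place of $C(R,\delta)$. We magnify by $1/\eps$. Since $v\to0$, the
slabs converge smoothly on bounded sets to the product of $(0,1)$ with the
catenoid, and $\eps^2\Lcal^*$ converges to the Jacobi operator of this
product. We normalize $w_j$ to have unit $L^2$ norm on the magnified region
$\{\varrho\le R\eps\}$.

The magnified integrals of $|\nabla w_j|^2$, and by \eqref{EHardy} of
$\varrho^{-2}w_j^2$, are then bounded. The derivative of $w_j$ along $(0,1)$
tends to zero in $L^2$, and so does $\eps^2\Lcal^*w_j$. By Rellich's theorem a
subsequence converges to a nonzero $\Gcal$-invariant Jacobi field $w_\infty$
of the catenoid, which satisfies $\int\rho^{-2}w_\infty^2<\infty$.

An invariant Jacobi field is determined by its value at the waist. So
$w_\infty$ is a multiple of the field induced by dilations, which tends to
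$T\ne0$ at infinity. The integral of $\rho^{-2}w_\infty^2$ then diverges, a
contradiction.
\end{proof}

We write $\|\cdot\|_{\sigma,i}$ for the $L^2$ norm on
$\Sigma_0\cap\{|s-\sigma|<i\}$.

\begin{lemma}
\label{LGarding}
For large $\sigma$ we have
$\|\nabla w\|_{\sigma,1}\le
C\big(\|w\|_{\sigma,2}+\|w'\|_{\sigma,2}+\|\Lcal^*w\|_{\sigma,2}\big)$.
\end{lemma}

\begin{proof}
Multiplying $w$ by a cut-off function of $s$ changes $\Lcal^*w$ by
$O(|w|+|w'|)$. So we may assume that $w$ is supported in $\{|s-\sigma|<2\}$.
Integration by parts gives
\[
\int|\nabla w|^2\le\int Qw^2+C\int\big(w^2+(w')^2+(\Lcal^*w)^2\big).
\]
On $\{\varrho\ge R\eps\}$ we have $Q\le C+CR^{2-2n}\varrho^{-2}$ by
\ref{Linit}(ii). We fix $R$ so large that by \eqref{EHardy} the contribution
of this region can be absorbed. On $\{\varrho\le R\eps\}$ we have
$Q\le C\eps^{-2}$. We divide $\{|s-\sigma|<2\}$ into consecutive slabs as in
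\ref{Lcore}, and sum the estimate there with $2R$ in place of $R$ and with
$\delta$ small. This absorbs the remaining contribution.
\end{proof}

The next lemma says that $\psi$ is the only slowly varying approximate
solution.

\begin{lemma}
\label{Lslow}
For large $\sigma$ and every $w$ there is $\beta\in\R$ with
$|\beta|\le C\|w\|_{\sigma,1}$, such that $\tilde w:=w-\beta\psi$ satisfies
\[
\|\nabla\tilde w\|_{\sigma,1}+\|\tilde w/\varrho\|_{\sigma,1}
\le C\big(\|w'\|_{\sigma,2}+\|\Lcal^*w\|_{\sigma,2}+|\beta|/\sigma\big).
\]
\end{lemma}

\begin{proof}
We choose $\beta$ so that $\tilde w$ is orthogonal to $\psi$ on
$\{|s-\sigma|<1\}$. The bound on $\beta$ follows from \ref{Linit}(v). By
\ref{LGarding}, \eqref{EHardy} and \ref{Linit}(v) it suffices to prove
\[
\|\tilde w\|_{\sigma,2}\le
C\big(\|\tilde w'\|_{\sigma,2}+\|\Lcal^*\tilde w\|_{\sigma,2}\big).
\]
If this fails, there are $\sigma_j\to\infty$ and $\tilde w_j$ with
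$\|\tilde w_j\|_{\sigma_j,2}=1$ for which the two norms on the right tend to
zero. By integration in $s$, the norms $\|\tilde w_j\|_{\sigma_j,1}$ are
bounded below. By \ref{LGarding} and \eqref{EHardy}, $\nabla\tilde w_j$ and
$\tilde w_j/\varrho$ are bounded in $L^2$ on $\{|s-\sigma_j|<1\}$. In
particular no $L^2$ mass concentrates where $\varrho$ is small.

A subsequence therefore converges strongly in $L^2$, on either sheet, to a
nonzero $O(n)$-invariant function $w_\infty\in H^1(E)$ which does not depend
on $s$. It satisfies $(\Delta+n)w_\infty=0$ away from $p_0$, and hence on $E$,
because a point has zero capacity. So $w_\infty$ is a multiple of $x$. But it
is orthogonal to $\lim\psi=Tx$, a contradiction.
\end{proof}

\subsection*{The weighted estimate}

\begin{prop}
\label{Papriori}
For every sufficiently large $p$ there is $C(p)$ such that, if $s_0$ is large
enough in terms of $p$, every smooth $w$ with compact support in
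$\Sigma_0\cap\{s>s_0\}$ satisfies
\[
\|s^{-p-1}w\|_{L^2}\le C(p)\,\|s^{-p}\Lcal^*w\|_{L^2}.
\]
\end{prop}

\begin{proof}
Let $f:=\Lcal^*w$ and $d\lambda:=W^{-1}d\mu\,ds$, which is uniformly
equivalent to the volume element $W\,d\mu\,ds$. We put
\[
X^2:=\int s^{-2p}(w')^2d\lambda,\qquad
Y^2:=\int s^{-2p-2}w^2d\lambda,\qquad
Z^2:=\int s^{-2p}f^2d\lambda.
\]
In this proof $\mathbf e$ denotes any quantity bounded in absolute value by
$C(p)s_0^{-1}(X^2+Y^2+Z^2)$.

\textit{Step 1: The energy identity.}
Let
$B_s(w,\phi):=\int_{\Lambda(s)}(\langle\nabla w,\nabla\phi\rangle-Qw\phi)\,W\,d\mu$.
For every $\phi$ we have
\begin{equation}
\label{Eweak}
\int f\phi\,W\,d\mu\,ds
=-\int w'\phi'\,d\lambda+m\int(w'+bw)\phi\,d\lambda-\int B_s(w,\phi)\,ds .
\end{equation}
We take $\phi:=s^{-p}(s^{-p}w)'=s^{-2p}(w'-pw/s)$. The left side is then at
most $C(p)Z(X+Y)$. We have
\[
\phi'=s^{-2p}\big(w''-3p\,w'/s+p(2p+1)\,w/s^2\big).
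\]
After integrating $w'w''$ by parts and using \ref{Linit}(iii), we see that the
first term on the right of \eqref{Eweak} is $\mathbf e$.

\textit{Step 2: The first order term.}
Integration by parts gives
\[
I:=\int s^{-2p-1}ww'\,d\lambda=(p+\tfrac12)Y^2+\mathbf e .
\]
Since $X^2-2(p+\frac12)I+(p+\frac12)^2Y^2$ is the integral of a square, we get
$X^2\ge(p+\frac12)^2Y^2+\mathbf e$. We apply this inequality to the portion
$(1-\frac1{4p+2})X^2$ of $X^2$ and conclude
\begin{equation}
\label{Efriction}
\int(w'+bw)\phi\,d\lambda=X^2-pI+\mathbf e
\ \ge\ \frac{X^2}{4p+2}+\frac p4\,Y^2+\mathbf e .
\end{equation}

\textit{Step 3: The variation of the links.}
With $\hat w:=s^{-p}w$ we have $B_s(w,\phi)=B_s(\hat w,\hat w')$. Hence
\[
-\int B_s(w,\phi)\,ds=\frac12\int s^{-2p}B_s'(w,w)\,ds,
\]
where $B_s'$ is obtained by differentiating the coefficients of $B_s$. By
\ref{Linit}(iv),
\[
|B_s'(w,w)|\le\frac Cs\int_{\Lambda(s)}
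\vartheta\,\big(|\nabla w|^2+\varrho^{-2}w^2\big)\,d\mu .
\]
On a slab $\{|s-\sigma|<1\}$ we write $w=\beta\psi+\tilde w$ as in
\ref{Lslow}. For $\beta\psi$ we use \ref{Linit}(v) and (vi), and for
$\tilde w$ we use $\vartheta\le C$. This gives
\[
\int_{\sigma-1}^{\sigma+1}|B_s'(w,w)|\,ds
\le\frac C{\sigma^2}\|w\|_{\sigma,1}^2
+\frac C\sigma\big(\|w'\|_{\sigma,2}^2+\|f\|_{\sigma,2}^2\big).
\]
If $s_0$ is large in terms of $p$, the weight $s^{-2p}$ varies by a factor of
at most two on each $\{|s-\sigma|<2\}$ which meets the support of $w$. Summing
over the slabs we obtain
\begin{equation}
\label{EB}
\Big|\int B_s(w,\phi)\,ds\Big|\le C_1Y^2+\mathbf e,
\end{equation}
where $C_1$ does not depend on $p$.

\textit{Step 4: The choice of constants.}
Combining \eqref{Eweak}, \eqref{Efriction} and \eqref{EB} we have
\[
\frac{m}{4p+2}X^2+\Big(\frac{mp}4-C_1\Big)Y^2\le C(p)Z(X+Y)+\mathbf e .
\]
We take $p$ with $mp/4\ge C_1+1$, and then $s_0$ so large that the terms $X^2$
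and $Y^2$ in $\mathbf e$ are absorbed. It follows that $X+Y\le C(p)Z$.
\end{proof}

\subsection*{The right inverse and the nonlinear terms}

We fix $p\ge m+6$ as in \ref{Papriori}. Since $n\ge3$, \eqref{Eeps} gives
$\eps\ge1/(Cs)$. So near any point $\Sigma_0$ has uniformly bounded geometry
after magnification by the value of $s$ at that point. We let $\|w\|_{j;q}$ be
the supremum of $s^q$ times the $C^{j,1/2}$ norm of $w$ on a ball of fixed
small radius in this magnified metric. The supremum is taken over the balls
centered in $\{s\ge s_0+1\}$.

\begin{corollary}
\label{Cinverse}
For large $s_0$ there is a linear map $\Rcal$, defined on the functions $f$
which are supported in $\{s\ge s_0+1\}$ and have $\|f\|_{0;p+2}<\infty$, such
that
\[
\Lcal\Rcal f=f\quad\text{on }\{s>s_0\},
\qquad
\|\Rcal f\|_{2;\,p-m/2}\le C\,\|f\|_{0;p+2}.
\]
The constant $C$ does not depend on $s_0$.
\end{corollary}

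\begin{proof}
The links have bounded volume, so $\|s^{p+1}f\|_{L^2}\le C\|f\|_{0;p+2}$. By
\ref{Papriori}, the functional $s^{-p}\Lcal^*\phi\mapsto\int f\phi$ is well
defined for test functions $\phi$ on $\{s>s_0\}$, and its $L^2$ norm is at
most $C\|f\|_{0;p+2}$. Let $s^pw$ represent it in the closure of its domain,
and put $\Rcal f:=w$. Then $\Lcal w=f$ weakly against invariant test
functions, and by averaging against all test functions. Interior Schauder
estimates on balls of radius comparable to $1/s$ give the stated bound.
\end{proof}

\begin{lemma}
\label{Lquad}
Let $\Hcal_w$ be the value of $\Hcal$ on the normal graph of $w$ over
$\Sigma_0$, and let $\Ncal(w):=\Hcal_w-\Hcal+\Lcal w$. Given $C_2$, if $s_0$
is large and $\|w_i\|_{2;\,p-m/2}\le C_2$ for $i=1,2$, then the graphs of the
$w_i$ are immersed and
\[
\|\Ncal(w_1)-\Ncal(w_2)\|_{0;p+2}
\le\frac{C\,C_2}{s_0}\,\|w_1-w_2\|_{2;\,p-m/2}.
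\]
\end{lemma}

\begin{proof}
After magnification by $s$ the geometry is bounded, and the graph functions
$sw_i$ are small in $C^{2,1/2}$. Scaling back the usual quadratic estimate, we
find that the local norm of $\Ncal(w_1)-\Ncal(w_2)$ is at most
\[
Cs^3\cdot C_2\,s^{m/2-p}\cdot s^{m/2-p}\,\|w_1-w_2\|_{2;\,p-m/2}.
\]
The lemma follows because $2p-m-3\ge p+3$.
\end{proof}

\section{Main results}

We denote by $B_r$ the open ball of radius $r$ about the origin of
$\R^{m+1}$, and by $D$ the open unit ball of $\R^m$.

\begin{theorem}
\label{Tmain}
For every $m\ge4$ there is a smooth proper minimal immersion
$F:D\setminus\{0\}\to B_1\setminus\{0\}$, with $F(\xi)\to0$ as $\xi\to0$, whose
associated varifold $\Vbf$ is a stationary integral varifold in $B_1$ with the
following properties.
\newline
(i). The unique tangent cone of $\Vbf$ at the origin is the hyperplane $P$
with multiplicity two.
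\newline
(ii). There is $c_m>0$ such that, as $r\to0$,
\[
\inf_{P'}\ r^{-m-2}\int_{B_r}\operatorname{dist}^2(\cdot,P')\,d\|\Vbf\|
=(c_m+o(1))\,|\log r|^{-2/(m-3)},
\]
where the infimum is over all affine hyperplanes $P'$.
\newline
(iii). Every sphere $\partial B_r$ with $0<r<1$ contains points where the
hypersurface is embedded and its tangent plane is perpendicular to $P$. The
orthogonal projection of the support of $\Vbf$ to $P$ omits the open positive
$x$-axis. In particular $\Vbf$ is not a multivalued graph over any
neighborhood of the origin in $P$.
\newline
(iv). All self-intersections of $F$ are transverse. The origin is a branch
point of $\Vbf$, and it is the only one.
\end{theorem}

\begin{proof}
\textit{Step 1: The fixed point argument.}
Let $\eta=\eta(s)$ be a cut-off function which vanishes for $s\le s_0+1$ and
equals one for $s\ge s_0+2$. Consider the map
\[
f\longmapsto\eta\,\big(\Hcal+\Ncal(\Rcal f)\big)
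\]
on the set of $f$ as in \ref{Cinverse} with $\|f\|_{0;p+2}\le1$. By
\ref{Linit}(i), \ref{Cinverse} and \ref{Lquad}, it is a contraction of this
set when $s_0$ is large. Let $f$ be its fixed point and $w:=\Rcal f$. On
$\{s\ge s_0+2\}$ we have
\[
\Hcal_w=\Hcal-f+\Ncal(w)=0 .
\]
The graph $\Sigma$ of $w$ is smooth by elliptic regularity, and $\Pi(\Sigma)$
is minimal.

For large $s_1$ the function $s$ is a proper submersion on
$\Sigma\cap\{s>s_1\}$, and its fibers are $n$-spheres. So this set is
diffeomorphic to $D\setminus\{0\}$. We define $F$ to be the restriction of
$e^{s_1}\Pi$ to it. We may increase $s_1$ below.

\textit{Step 2: The tangent cone.}
The function $w$ and its gradient are $O(s^{-5})$, which is $O(\eps^5)$, and
$u\in\eps^{n-1}\varrho^2\Scal$. By \ref{Llink} the links of $\Sigma$ therefore
converge to $E$ with multiplicity two, and the convergence is in $C^1$ away
from $p_0$. The volume of their part $\{\varrho\le\delta\}$ is at most
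$C\delta^n$. Moreover $\langle\partial_s,N\rangle\to0$ uniformly. This proves
(i). In particular $\|\Vbf\|(B_r)\le Cr^m$, so by cutting off test fields near
the origin we see that $\Vbf$ is stationary in $B_1$.

\textit{Step 3: The rate of convergence.}
On the links $|z|\le C\eps$. By \ref{Llink}(ii), their two sheets are given
away from $p_0$ by
\begin{equation}
\label{Esheets}
z=\pm\big(T\eps\,x+o(\eps)\big),
\end{equation}
where the error is small in $C^1$. By \eqref{Eeps}, $\eps$ is decreasing and
$\eps(s+t)/\eps(s)\to1$ for each fixed $t$. Hence
\[
r^{-m-2}\int_{B_r}z^2\,d\|\Vbf\|
=(2T^2+o(1))\,\eps^2(s_1-\log r)\int_{P\cap B_1}x^2 .
\]
By the reflection symmetry, the barycenter of $\|\Vbf\|$ restricted to $B_r$
lies in $P$, and $\partial_z$ is an eigenvector of its covariance matrix. By
(i) it belongs to the smallest eigenvalue when $r$ is small. So $P'=P$ attains
the infimum in (ii). Since $n-2=m-3$, (ii) follows from \eqref{Eeps}.

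\textit{Step 4: The neck and the self-intersections.}
The bridge of $\Lambda_\eps$ is embedded and has a tubular neighborhood of
radius comparable to $\eps$. Our perturbations move it by $O(\eps^2)$ with
small gradient, so it remains embedded. By symmetry the tangent planes along
the waist are perpendicular to $P$. Every point of a link with $x>0$ has
$\rho\ge\eps/2$. This proves (iii).

Outside the bridge the hypersurface consists of two graphs over $P$ which are
reflections of each other. They meet only where $z=0$, and they do so
transversally by \eqref{Esheets}. So no point other than the origin is a
branch point. If $\Vbf$ were a sum of smooth embedded hypersurfaces near the
origin, then by (i) its tangent planes would converge to $P$ there. This
contradicts (iii), and the proof of (iv) is complete.
\end{proof}

\begin{corollary}
Let $m\ge4$ and $0\le j\le m-4$. There is a stationary integral $m$-varifold
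in the unit ball of $\R^{m+1}$ whose branch set is a $j$-dimensional disc, and
which is a smoothly immersed hypersurface outside this disc. At each branch
point the tangent cone is a hyperplane of multiplicity two, and the quantity
in \ref{Tmain}(ii) is comparable to $|\log r|^{-2/(m-j-3)}$.
\end{corollary}

\begin{proof}
We apply \ref{Tmain} in dimension $m-j$, take the product with $\R^j$, and
restrict to the unit ball.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
D.~Adams and L.~Simon,
\emph{Rates of asymptotic convergence near isolated singularities of geometric
extrema}, Indiana Univ. Math. J. \textbf{37} (1988), 225--254.

\bibitem{All}
W.~K. Allard,
\emph{On the first variation of a varifold},
Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{AA}
W.~K. Allard and F.~J. Almgren, Jr.,
\emph{On the radial behavior of minimal surfaces and the uniqueness of their
tangent cones}, Ann. of Math. (2) \textbf{113} (1981), 215--265.

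\bibitem{BMW}
S.~Becker-Kahn, P.~Minter and N.~Wickramasekera,
\emph{On the nature of stationary integral varifolds near multiplicity 2
planes}, preprint, 2025.

\bibitem{Be}
C.~Bellettini,
\emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via
iteration \`a la De Giorgi}, Invent. Math. \textbf{240} (2025).

\bibitem{BDF}
C.~Brena, C.~De~Lellis and F.~Franceschini,
\emph{On the regularity of stationary varifolds}, preprint, 2025.

\bibitem{GL}
R.~Gulliver and H.~B. Lawson, Jr.,
\emph{The structure of stable minimal hypersurfaces near a singularity},
Proc. Sympos. Pure Math. \textbf{44}, Amer. Math. Soc., 1986, 213--237.

\bibitem{Ka}
N.~Kapouleas,
\emph{Minimal surfaces in the round three-sphere by doubling the equatorial
two-sphere, I}, J. Differential Geom. \textbf{106} (2017), 393--449.

\bibitem{Kr}
B.~Krummel,
\emph{Existence and regularity of multivalued solutions to elliptic equations
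and systems}, Comm. Anal. Geom. \textbf{27} (2019).

\bibitem{MM}
A.~Malchiodi and M.~Montenegro,
\emph{Multidimensional boundary layers for a singularly perturbed Neumann
problem}, Duke Math. J. \textbf{124} (2004), 105--143.

\bibitem{MX}
P.~Minter and Z.~Xiao,
\emph{An optimal regularity theory for immersed stable minimal hypersurfaces
with small singular set}, arXiv:2605.05041.

\bibitem{Ot}
T.~Otsuki,
\emph{Minimal hypersurfaces in a Riemannian manifold of constant curvature},
Amer. J. Math. \textbf{92} (1970), 145--173.

\bibitem{Si}
L.~Simon,
\emph{Asymptotics for a class of non-linear evolution equations, with
applications to geometric problems},
Ann. of Math. (2) \textbf{118} (1983), 525--571.

\bibitem{SW}
L.~Simon and N.~Wickramasekera,
\emph{A frequency function and singular set bounds for branched minimal
immersions}, Comm. Pure Appl. Math. \textbf{69} (2016), 1213--1258.

\end{thebibliography}

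\end{document}
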